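# On the parity of 2-Selmer ranks over number fields

Claude

*Autonomous unpublished manuscript*

Let
$$E: y^2=x^3+Ax+B\qquad (A,B\in K)$$
be an elliptic curve of discriminant $\Delta$ over a number field $K$. Write $s_p(E/K)$ for the $\mathbf Z_p$-corank of its $p^\infty$-Selmer group and $w(E/K)$ for the product of its local root numbers. Whenever $L(E/K,s)$ satisfies the expected functional equation, $w(E/K)=(-1)^{r_{an}(E/K)}$. We study the case $p=2$ of the

**Parity conjecture for Selmer groups:** $\quad(-1)^{s_p(E/K)}\overset{?}{=}w(E/K)$.

**Theorem A.** *Let $E$ be an elliptic curve over a number field $K$. Assume that*
$$K(\sqrt\Delta)\cap\mathbf Q(\mu_{2^\infty})\ \text{ is a totally real subfield of }K.\tag{Cyc}$$
*Then $(-1)^{s_2(E/K)}=w(E/K)$.*

The reduction of $E$, the degree of $K$ and the Galois group of its normal closure are arbitrary. If $K$ has a real place, or a prime above $2$ of odd ramification index, then (Cyc) excludes only three classes of $\Delta$ in $K^\times/K^{\times2}$. For such $K$ it holds as soon as $\Delta$ has odd valuation at one odd prime.

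Over $\mathbf Q$ the conjecture was proved by Monsky [Mo] for $p=2$, by Nekovář [Ne1] for good ordinary $p$, and by T. and V. Dokchitser [DD1] in general. It is also known over totally real fields (see [Ne2], [GM]), for curves with a $p$-isogeny ([DD2], [Ce]), and, for $p=2$, over quadratic extensions of a field of definition [DD2]. It would follow from the finiteness of Tate–Šafarevič groups [DD2]. The preprint [Geh] quotes a proof of this finiteness by OpenAI; I have not examined that proof and make no use of it.

The Tate module of $\mathrm{Res}_{K/\mathbf Q}E$ has repeated Hodge–Tate weights, which puts it beyond the usual automorphic methods. We express its trace modulo $2$ as a polynomial in the traces of representations having regular, potentially automorphic lifts. Tensor products of these lifts are then treated by congruences with non-tempered forms, following an idea of Bellaïche–Chenevier [BeCh] and Skinner–Urban [SU]. This uses Arthur's classification [Ar], whose last ingredients are supplied by the preprints [AGIKMS] and [HD].

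Throughout, $L/\mathbf Q_2$ is a finite extension, enlarged when necessary, with integers $O$, uniformizer $\varpi$ and residue field $k$. The cyclotomic character $\omega$ has Hodge–Tate weight $1$, and symplectic representations have multiplier $\omega$. "Pure" means geometric, with pure Weil–Deligne representations at all finite places. "Lie-irreducible" means absolutely irreducible on every open subgroup. For a pure symplectic representation $W$ of $G_F$, or a lattice in it, put
$$\delta(W)=(-1)^{\dim H^1_f(F,W[1/2])}\,\varepsilon(W).$$
This sign is multiplicative in direct sums and invariant under induction.

## 1. Congruences modulo 2

In this section we adapt the method of [MR] and [KMR] to tensor products with ramified $2$-adic coefficients. The field $F$ is totally real.

**1.1** A *pair* $(T,N)$ over an $O$-algebra $R$ consists of two Galois modules, free over $R$. The module $T$ has a perfect alternating form $\lambda$ with values in $R(1)$. The module $N$ has even rank and a non-degenerate quadratic form $Q$, and the Galois group acts through $SO(N)$. Put $W=T\otimes N$.

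Choose a bilinear form $b$ with $b(x,x)=Q(x)$. The cocycle $\lambda\otimes b$ defines a central extension of $W$ by $R(1)$. Replacing $b$ by $b+m-m^t$ changes it by the coboundary of $x\mapsto(\lambda\otimes m)(x,x)$, a function depending only on $m-m^t$. The extension is therefore canonical, Galois equivariant and compatible with base change. Its connecting map
$$q:H^1(-,W)\longrightarrow H^2(-,R(1))$$
is a quadratic form whose polar form is the cup product, up to sign (cf. [PR]).

**1.2** Fix a place $v$ and let $R$ be complete local Noetherian. Represent the cohomology of $W$ at $v$ by a minimal complex $C^0\to C^1\to C^2\to\cdots$ of finite free $R$-modules. Being functorial in $R$, the map $q$ is a homogeneous quadratic function on the scheme of $1$-cocycles. Extend it to a quadratic form on $C^1$. This form is non-degenerate by Tate duality.

Recall that Lagrangians fall into two families, also in characteristic $2$. The parity of the dimension of an intersection is constant over a connected base.

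Let $R=O$. Call $W$ *good* if $v$ is real, or if $H^0=0$ and $H^1_f=H^1_g$ for $W[1/2]$; for $v\nmid2$ we put $H^1_g=H^1$. Pure representations are good. For good $W$, the cocycles with class in $H^1_f(F_v,W[1/2])$ form a Lagrangian $\tilde{\mathcal L}\subset C^1$. Let $\mathcal L(W)\subset H^1(F_v,\bar W)$ be its reduction. Fix a reference Lagrangian $\mathcal L_0$ and put
$$\kappa_v(W)=(-1)^{\dim\mathcal L(W)\cap\mathcal L_0},\qquad\lambda_v(W)=\kappa_v(W)\,\varepsilon_v(W).$$
At a real place, each pair of Hodge–Tate weights $\{h,1-h\}$ with $h\ge1$ contributes $(-1)^h$ to $\varepsilon_v$.

**Lemma 1.3.** *Let $W,W'$ be pure and come from pairs with the same reduction. Assume that $\bar W$ is a direct sum of representations induced from characters. Then $\delta(W)\delta(W')=\prod_v\lambda_v(W)\lambda_v(W')$.*

*Proof.* Characters with values in $k^\times$ have odd order. By Shapiro's lemma and Chebotarev's theorem, $H^1(G_{F,S},\bar W)$ injects into $\bigoplus_{v\in S}H^1(F_v,\bar W)$ for large $S$. By duality the same holds for $H^2$. Hence the minimal global complex $C_{gl}$ is a direct summand of $C=\bigoplus_{v\in S}C_v$ in each degree $\le2$. By Poitou–Tate, $C^1_{gl}$ has half the rank of $C^1$.

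The reciprocity law says that $q$ vanishes on the scheme of global cocycles. So on $C^1_{gl}$ we have $q(x)=\sum\phi_i(x)\psi_i(dx)$ for linear forms $\phi_i,\psi_i$. Extend these forms to $C$ and subtract the sum from $q$. This changes neither $q$ on cocycles nor $q$ modulo $\varpi$, and it makes $C^1_{gl}$ a Lagrangian. Intersecting it with $\bigoplus\tilde{\mathcal L}_v$, over $L$ and over $k$, gives
$$\dim H^1_f(F,W[1/2])+\dim H^0(F,\bar W)\equiv\dim\Big(H^1(G_{F,S},\bar W)\cap\bigoplus_v\mathcal L_v(W)\Big)\pmod2.$$
Compare this with the same formula for $W'$. ∎

**Lemma 1.4.** (i) *Consider an irreducible family of local pairs which is potentially crystalline of fixed type if $v\mid2$, and has monodromy of constant rank if $v\nmid2\infty$. Then $\kappa_v$, and for finite $v$ also $\lambda_v$, is constant on its good points.*

(ii) *$\mathcal L(W)$ is locally constant among good $W$ which are semistable over a fixed extension of $F_v$ and have bounded weights.*

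(iii) *Let $W,W'$ be good and come from pairs with the same reduction. Suppose that $T,T'$ (or $N,N'$) contain stable Lagrangians with the same reduction, giving $X\subset W$ and $X'\subset W'$. Then $\kappa_v(W)\kappa_v(W')=(-1)^{\chi(X)+\chi(X')}$. Here $\chi(X)$ is the dimension of the preimage of $H^1_f(W[1/2])$ in $H^1(X[1/2])$, minus $\dim H^0(X[1/2])$.*

*Proof.* By [Liu], being semistable over a fixed field with weights in a fixed interval amounts to being killed by a fixed ideal of the completed group algebra. So $\tilde{\mathcal L}$ is cut out by linear equations varying with $W$, and it has constant dimension at good points. This proves (ii). It also proves (i), because $\varepsilon_v$ is a regular function with values $\pm1$ on such a family (use [Ki] if $v\mid 2$).

For (iii), work over $R=O\times_kO$ and multiply the extension class of $T$ (or $N$) by a variable $s$. Take $C=C_X\oplus C_{W/X}$, with both summands minimal and the off-diagonal differential multiplied by $s$. Give $x\in C^1_X$, $y\in C^1_{W/X}$ and $s$ the weights $1,-1,2$. Then $q$ has weight $0$, so it has an extension of the form $\beta(x,y)+s\,q_1(y)$. Putting $s=0$ shows that $\beta$ is perfect. Putting $s=1$, we obtain a non-degenerate form for which $C^1_X$ is a Lagrangian over $R$. Over $L$ it meets $\tilde{\mathcal L}$ in dimension $\mathrm{rk}\,C^0_X+\chi(X)$, and similarly for $W'$. ∎

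**Corollary 1.5.** *Let $W,W'$ be good and come from pairs with the same reduction.*

(i) *If $v\nmid2\infty$ and either $T,T'$ or $N,N'$ are unramified, then $\lambda_v(W)=\lambda_v(W')$.*

(ii) *If $v$ is real, $T$ and $T'$ lie in one irreducible family, and the traces of complex conjugation on $N,N'$ agree modulo $4$, then $\kappa_v(W)=\kappa_v(W')$.*

*Proof.* (i) Unramified lifts form a smooth family. By 1.4(i) we may move both unramified factors to one point, at which Frobenius is a general element of a Borel subgroup. Then 1.4(iii) applies with $\chi=0$, and $\varepsilon_v=\det X(-1)=1$.

(ii) We may assume that $T=T'$. Take the fixed part of $T$ as Lagrangian. Then $\dim H^0(X[1/2])$ and $\dim H^0(X'[1/2])$ have the same parity. ∎

**Lemma 1.6.** *Let $T$ be a pure symplectic lattice whose reduction is a direct sum of representations induced from characters. Let $g$ be a Hilbert newform over $F$ with trivial central character and weights $\ge4$, nearly ordinary above $2$, with trivial semisimplified reduction. Assume that no odd place is ramified for both $T$ and $g$. Then $\delta(T\otimes\mathrm{Sym}^{2j}V_g(-j))=\delta(T)$ for all $j\ge0$, where $\det V_g=\omega$.*

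*Proof.* After enlarging $O$, there is a lattice $T_g$ with trivial reduction. For $j\ge1$ compare $(T,\mathrm{End}(T_g)^{\otimes j})$ with the pair in which the second factor has trivial action. Corollary 1.5 deals with the odd places, and with $\kappa_v$ at the real ones.

Above $2$ apply 1.4(iii), using the ordinary line in one factor $T_g$. The Weil–Deligne representation of $W$ is that of $X\oplus X^*(1)$, and $\chi(X)$ is the number of positive weights $h$ of $X$. Moreover $\varepsilon_v(W)=(-1)^{\sum h}\det X(-1)$, and $\det X$ is a square. Hence $\prod_{v\mid2}(-1)^{\chi(X)}\prod_{v\mid2\infty}\varepsilon_v=1$ for both pairs.

By Lemma 1.3, $\delta(T\otimes\mathrm{End}(T_g)^{\otimes j})=\delta(T)^{4^j}=1$. This tensor power is a sum of an even number of even symmetric powers, the top one occurring once. Induction on $j$ finishes the proof. ∎

## 2. Generic 2-torsion

In this section we single out the residual representations that will be lifted. The base field $F$ is again totally real.

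**2.1** Let $K/F$ be finite and $U:G_K\to GL_2(\mathbf F_2)=S_3$. Every such $U$ is the $2$-torsion of an elliptic curve. Put $\bar V=\mathrm{Ind}_K^FU$, let $n=\dim\bar V$, and let $t_{K,U}:G_F\to\mathbf F_2$ be the trace of $\bar V$.

If $U$ is surjective, it is induced over $k$ from an anticyclotomic cubic character of a quadratic extension $M/K$. So $\bar V\otimes k$ is monomial, with basis indexed by $Y=\mathrm{Hom}_F(M,\bar{\mathbf Q})$. Let $y\mapsto\bar y$ be the involution of $Y$ over $K$. We call $(K,U)$ *generic* if $U$ is surjective and:

- (G0) $M\cap F(\mu_{2^\infty})=F$.
- (G1) Some element of $G_F$ has order $3$ on one plane $\langle y,\bar y\rangle$ and is trivial on the others.
- (G2) $M=KM_0$, where $M_0/K_0$ is quadratic, $F\subset K_0$, and $K/K_0$ is cyclic of prime degree $\ell>\max(5,[M_0:F])$. Some element of $G_F$ acts on $Y$ with order $\ell$, moving only points above one embedding of $K_0$.

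**Lemma 2.2.** (i) *Let $(K_0,U_0)$ be surjective and satisfy (G0). Let $\gamma,\gamma'\in G_F$ have odd (supernatural) order. There is a generic $(K,U)$ with $t_{K,U}=t_{K_0,U_0}$ at $\gamma$ and $\gamma'$.*

(ii) *Let $(K,U)$ be generic and $\Sigma$ a finite set of finite places. There is a generic $(K^\flat,U^\flat)$ with totally real splitting field which is isomorphic to $(K,U)$ over $F_v$ for all $v\in\Sigma$.*

*Proof.* (i) Fix a large prime $\ell$. By class field theory, there are infinitely many primes of $K_0$, lying over distinct completely split places of $F$, each of which is the conductor of a character of order $\ell$. A suitable non-trivial product of these characters is trivial on any given finite set of elements.

Choose it to be trivial on the conjugates of $\gamma,\gamma'$ lying in $G_{K_0}$, which form finitely many classes, and let it define $K$. Inertia gives (G2). In the same way, multiply the cubic character of $M=KM_0$ by an anticyclotomic cubic character, trivial on those conjugates, whose inertia gives (G1). Each fixed point of $\gamma$ or $\gamma'$ is replaced by $\ell$ fixed points with the same trace.

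(ii) By weak approximation, choose totally real $K_0^\flat\subset M_0^\flat$ with the required completions and totally ramified over $F$ at an auxiliary odd place. This gives (G0). By Grunwald's theorem, choose the characters of orders $\ell$ and $3$ with the required local components. Modify them as in (i) by characters which are trivial above $\Sigma$. ∎

**2.3** A *block* of a matrix $g$ is a generalized eigenspace consisting of a single Jordan block. A *test element* for $g$ is a polynomial in $g$ supported on a block.

Let $(K,U)$ be generic and let $\Gamma$ be the image of $G_{F(\mu_{2^\infty})}$ in $GL(\bar V)$. Fix a prime $\ell'>n$. Let $H=\Gamma\times(\mu_{\ell'}\wr S_n)$ act on $\bar V\otimes k^n$.

**Lemma 2.4.** (i) *The test elements of $\Gamma$ belonging to eigenvalues $\neq1$ span $\mathrm{End}(\bar V\otimes k)$.*

(ii) *Let $G\to H$ be surjective and $0\ne\phi\in H^1(G,\mathrm{End}(\bar V\otimes k^n))$. There are $g\in G$ and a test element $e$ for $g$ with $\mathrm{tr}(e\,\phi(g))\ne0$.*

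*Proof.* (i) The group $\Gamma$ is transitive on $Y$ by (G0). Its diagonal subgroup is $D=(\mathbf Z/3)^{n/2}$. The quotient $\Gamma/D$ is an extension of a group $\Gamma_0$ of order prime to $\ell$ by $(\mathbf Z/\ell)^{[K_0:F]}$.

The span in question is stable under $\Gamma$ and contains the diagonal matrices by (G1). The other weight spaces of $D$ are spanned by matrix units $E_{y'y}$ and $E_{\bar y\bar y'}$, with $y\ne y'$; these coincide if $y'=\bar y$.

Choose an element of $\Gamma_0$ taking $y|_{M_0}$ to $y'|_{M_0}$. Lift it to an element of order prime to $\ell$ and multiply by a generator of the factor $\mathbf Z/\ell$ below $y$. For the resulting $g$, the points $y,y'$ lie on one cycle $C$, of length $m\ell$ with $\ell\nmid m$. All cycles other than $C,\bar C$ have length prime to $\ell$. If $C\ne\bar C$, modify $g$ by $D$ so that the scalar $g^{m\ell}|_C\in\mu_3$ is not $1$. Then every eigenvalue of order divisible by $\ell$ gives a block.

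Write $y'=g^iy$. For a suitable $a\in\mu_3$, the restrictions to $C$ of $g^i(g^m-a)$ and $g^{i-m}(g^m-a)$ are sums of test elements. Both have non-zero $(y',y)$ entry. If $y'\ne\bar y$, one of them has zero $(\bar y,\bar y')$ entry, since $-i$ cannot be congruent to both $i+m$ and $i-m$ modulo $m\ell$. By symmetry both matrix units lie in the span.

(ii) Choose a prime $\ell''$ with $\ell<\ell''<2\ell\le n$. In $\mu_{\ell'}\wr S_n$, consider the elements which are trivial except on one cycle of length $1$ or $\ell''$, with non-trivial cycle product. Their rank one eigenprojectors span $M_n(k)$, and their orders are prime to $|\Gamma|$. Hence the test elements of $H$ span $\mathrm{End}(\bar V\otimes k^n)$. This proves (ii) if $\phi$ is non-zero on $\ker(G\to H)$.

Otherwise $\phi\in H^1(H,\mathrm{End})$. Taking invariants under the diagonal subgroup, which has odd order, and applying Shapiro's lemma identifies this group with $\mathrm{Hom}(H_{(y,1)},k)$. Here $H_{(y,1)}$ is the stabilizer of a basis line. Choose an element on which this homomorphism is non-zero.

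Modify its first component as in (i), so that $y$ lies on an $\ell$-cycle. Modify its second component by a diagonal matrix, so that only the fixed point $1$ has non-trivial cycle product. The new element has a simple eigenvalue on this $\ell$-cycle. For its projector $e$, the trace $\mathrm{tr}(e\,\phi(g))$ is the chosen non-zero value. ∎

## 3. Automorphic lifts

In this section we lift a generic $\bar V$ to regular, potentially automorphic representations. Thorne's $2$-adic theorem [Th1] does not apply, because the residual image need be neither adequate nor strongly odd. We use Taylor–Wiles places with non-semisimple Frobenius, and replace patching by the following lemma.

A sequence $z_1,\dots,z_D$ is *independent* on a module $\mathcal M$ if $\sum z_im_i=0$ implies that all $m_i\in(z)\mathcal M$.

**Lemma 3.1.** *Let $P$ be a complete Noetherian local ring of dimension $D$. Let $\mathfrak c\subset\mathfrak p$ be non-maximal primes and let $c\in P$ satisfy $c\,\mathfrak c=0$. For every $j$ there is $t$ with the following property. If $B$ is a $P$-algebra and $z_1,\dots,z_D\in\mathfrak p^tB$ is independent on a $B$-module $\mathcal M$, then $c\mathcal M\subset\mathfrak m_P^j\mathcal M$.*

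*Proof.* Choose a system of parameters $s$ in $\mathfrak m_P^j$ and generators $f$ of $\mathfrak p\cap(s)$. By the Hartshorne–Lichtenbaum theorem $H^D_{\mathfrak p}(P/\mathfrak c)=0$, so $c$ kills $H^D_{\mathfrak p}(P)$. Hence, for some $a$, the map of Koszul cochain complexes $K^\bullet(s)\to K^\bullet(f^a)$ takes $c\in K^D(s)$ to a coboundary.

Choose $t$ with $\mathfrak p^t\subset(f^a)$. Composing with $K^\bullet(f^a)\to K^\bullet(z)$ gives $z=As$ with $c\det A\in(z)$. Brochard's lemma ([Br], Lemma 2.1) states that, for independent $z=As$, the relation $(\det A)m\in(z)\mathcal M$ implies $m\in(s)\mathcal M$. ∎

**Proposition 3.2.** *Let $\mathcal F^+$ be totally real of degree divisible by $4$. Assume that $\mathcal F=\mathcal F^+(i)$ is unramified over $\mathcal F^+$ at all finite places and split above $2$. Let $\rho':G_{\mathcal F}\to GL_d(O)$, with $d=n^2$, be regular, polarized with multiplier $\omega$, and automorphic. Assume that $\rho'$ is unramified outside $2$, crystalline above $2$, and that $\bar\rho'(G_{\mathcal F(\mu_{2^\infty})})=H$.*

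*Let $R$ classify the totally odd polarized deformations which are unramified outside $2$ and lie above $2$ on the same crystalline components as $\rho'$. Then $R$ is finite over $O$, and all its points of characteristic zero are automorphic.*

*Proof.* Let $x:R\to\mathcal D$ be the normalization of a one-dimensional integral quotient. We may assume that $\mathcal D$ has residue field $k$; let $u$ be a uniformizer. Suppose that $\mathcal D$ has characteristic $2$, or that $x$ is not automorphic. We derive a contradiction.

*Auxiliary places.* Work with the group $\mathcal G_d$ of [CHT], and let $T$ be the set of places of $\mathcal F^+$ above $2\infty$. The classes in $H^1(G_{\mathcal F^+,T},\mathrm{ad})$ which vanish over $\mathcal F(\mu_{2^\infty})$ form a space of dimension $2$. By Lemma 2.4, all other classes are detected by finitely many $g_j\in G_{\mathcal F(\mu_{2^\infty})}$ with blocks $J_j$. Put $m=\sum\dim J_j$.

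If $x$ has characteristic zero, we may take $\rho_x(g_j)$ semisimple, because such elements contain a dense open subset of every component of a reductive group. Its eigenvalues on the block are then distinct, as the block is cyclic.

For each $\nu$ choose split places $q_j$ of norm $\equiv1\bmod2^\nu$, with Frobenius tending to $g_j$. Let $R_\nu$ be the ring in which ramification is allowed at $q_j$ on the block $J_j$ only. Above $2$ allow all lifts of the given weights which are semistable over a fixed large extension. Let $P_2$ be the completed tensor product of these local rings.

The $T$-framed ring is $R_\nu[[z]]$, with $|T|d^2$ variables $z$. At a real place $v$ the lifting ring is smooth and parametrizes symmetric matrices $A_v$. The completed tensor product of all the local rings at $T$ has dimension $1+|T|d^2$. Each $q_j$ contributes $\dim J_j$ to the Greenberg–Wiles formula. Since $H^0(\mathrm{ad}(1))=k$, the ring $R_\nu[[z]]$ has at most $2-1+m$ generators over the local rings. This is one too many.

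*The extra generator.* The determinant modulo squares is a character of $\mathcal G_d$. Evaluate it on the principal idele $-1$, which is a square above $2$ and at the $q_j$. We find that $\prod_{v\mid\infty}\det A_v$ is a square in $R_\nu[[z]]$.

Put $B=R_\nu[[z,u]]$ and $D=2+m+|T|d^2$. Let $\mathfrak P$ be the kernel of the surjection $B\to\mathcal D$ with $z\mapsto0$. There is a surjection $P_2[[u,x_0,\dots,x_e]]\to B$ from a ring of dimension $D+1$, with all $x_i$ mapping into $\mathfrak P$. Its kernel contains an element $f=a^2-\prod\det A_v$.

Reduce $f$ modulo $(\mathfrak m_{P_2},u)$. If some $\bar A_v$ is not alternating, it has a non-zero linear term. Otherwise its quadratic term has polar form of rank $\ge d$, coming from products of diagonal entries of the $A_v$. In this second case the kernel of the linear term over $\mathcal D$ contains a primitive vector on which the quadratic term is a unit.

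After a linear change of variables, the image of $f$ in $\mathcal D[[x_0]]$ is therefore a unit times $x_0$ or $x_0^2$. Put $P=P_2[[u,x_1,\dots,x_e]]$ and $\mathfrak p=\ker(P\to\mathcal D)$. These do not depend on $\nu$, we have $\dim P=D$, and $\mathfrak P^2\subset\mathfrak pB$.

*Automorphic forms.* Use the definite unitary group, with a fixed small level above $2$. At $q_j$ take the parahoric subgroup of type $(1,\dots,1,d-\dim J_j)$. Pass to the subgroup with quotient $\Delta_\nu=(\mathbf Z/2^\nu)^m$, generated by elements $\delta_i$. Localize at $\bar\rho'$, and localize the operators attached to the factors $GL_1$ at the eigenvalue of $J_j$.

The resulting module $\mathcal M_\nu$ is free over $O[\Delta_\nu]$. By local-global compatibility it is an $R_\nu$-module, since the complementary factor at $q_j$ is spherical. The coefficients $y_1,\dots,y_m\in\mathfrak P$ of the characteristic polynomials of $\tau-1$ on the blocks ($\tau$ a generator of tame inertia) act as the elementary symmetric functions of the corresponding $\delta_i-1$.

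Choose a distinguished polynomial $p(u)\in\mathfrak P$ over $R_\nu$. Then $\mathcal M=\mathcal M_\nu[[z,u]]$ is free over $O[[z,p]][\Delta_\nu]$. Consequently, for fixed $a,t$ and large $\nu$, the $D$ elements $\varpi^{at},y^t,z^t,p^t$ generate an ideal $I$ with
$$I\mathcal M/I^2\mathcal M\cong(\mathcal M/I\mathcal M)^D.\tag{1}$$
In particular they are independent.

Let $\mathfrak c$ be the minimal prime of $P$ given by the chosen components. By purity $\rho'$ is a smooth point of $P_2[1/2]$ ([Al]), so some $c$ with $c\,\mathfrak c=0$ has $c(\rho')\ne0$. As $\mathcal M$ has a quotient $O$ belonging to $\rho'$, we have $c\mathcal M\not\subset\mathfrak m_P^j\mathcal M$ for some $j$ independent of $\nu$. If $\varpi\in\mathfrak P$, this contradicts Lemma 3.1.

Otherwise $x$ is not automorphic. Choose $b$ in the deformation ring without auxiliary places which kills the forms unramified at the $q_j$ and has $b(x)\ne0$. Lift it to $R_\nu$. A form with monodromy at $q_j$ is killed by $\prod_{i\ne i'}(\alpha_i-Nq_j\,\alpha_{i'})$, where the $\alpha_i$ are the Frobenius eigenvalues on the block.

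The product of $b$ and these elements kills the $\Delta_\nu$-coinvariants of $\mathcal M_\nu$, and its value at $x$ has bounded valuation. A bounded power of it maps $\mathcal M$ into $(y^{2t})\mathcal M$. So there are $a$, independent of $\nu$, and $y_0\in\mathfrak P$ with $(\varpi^a-y_0)\mathcal M\subset(y^{2t})\mathcal M$. By (1) the sequence $y_0^t,y^t,z^t,p^t$ is independent, and Lemma 3.1 again gives a contradiction. ∎

We shall use the theorem of Patrikis and Taylor ([PT], Thm. 2.1): finitely many pure, regular, totally odd, polarized compatible systems become sums of automorphic ones over a common CM or totally real extension. This extension can be chosen Galois over a given base and disjoint from a given field.

**Lemma 3.3.** *Let $\bar V$ be generic. There is a totally real $F'/F$, disjoint from any given finite extension, such that $\bar V|_{G_{F'(i)}}$ has a polarized automorphic lift $r_0$ with multiplier $\omega$. It can be chosen ordinary and potentially crystalline above $2$, with consecutive weights, and potentially unramified elsewhere.*

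*Proof.* We use an eigenspace in the Dwork family, as in [Qi]. It is chosen so that both types of symmetric forms modulo $2$ occur at real points.

*Parameters.* For $\deg h<n/2$ consider $g(x)=(x+1)^n+xh(x)^2$ in characteristic $2$. It is separable if $h(1)\ne0$. Its roots are the squares of the roots $y_i$ of $(y+1)^n+yh(y^2)$.

Any $n/2$ distinct non-zero $y_i$ determine $h$. So the geometric Galois group of this family is $n/2$-transitive, and contains $A_n$ because $n\ge14$. The stabilizer of $y_1,y_2$ has no quotient $\mathbf Z/3$, so $y_1/y_2$ is not a cube in the splitting field. It follows that $\prod y_i=1$ generates all relations among the $y_i$ modulo cubes.

Apply the Lang–Weil estimate over $\mathbf F_{4^f}$, for a large prime $f$. For a positive proportion of $h$, all roots of $g$ are cubes in that field. Their common order $N$ is then prime to any prescribed integer. Discarding a negligible set of $h$, we may assume that $h(1)\ne0$, that $g$ has more than four terms, and that its set of roots is stable under no map $x\mapsto x^{-2^j}$.

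*Monodromy.* Write the roots of $g$ as $\zeta_N^{b_i}$. In the primitive cohomology of $\sum X_i^N=Nt\prod X_i$, take the eigenspace whose label consists of $n+1$ zeros and all the non-zero residues other than the $b_i$. By [Kat], Thm. 5.3, it is the pull-back under $t\mapsto t^N$ of a hypergeometric system of rank $n$. The local monodromies are regular unipotent at $\infty$, a transvection at $1$, and have eigenvalues $\zeta_N^{b_i}$ at $0$. In particular the Hodge–Tate weights are consecutive.

By Levelt's theorem, the reduction has the following model. On $k[x]/(x+1)^n$ let $A$ be multiplication by $x$, and let $T(p)=p+l(p)$. The linear form $l$ is chosen so that $AT$ has characteristic polynomial $g$. The shape of $g$ says exactly that $l$ vanishes on squares.

The group $\langle A,T\rangle$ is irreducible. It is generated by conjugates of $T$, since $A$ has $2$-power order and $AT$ has odd order. Our conditions on $g$ show that it is not monomial and preserves no bilinear or hermitian form. By the classification of irreducible groups generated by transvections [Kan], it is $SL_n(k_0)$ for a finite field $k_0$.

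The decomposition group at $\infty$ acts modulo $2$ by a conjugate self-dual character times unipotent matrices. Remove this character by a twist of finite order. The arithmetic monodromy over $F(\mu_{4N})$ is then $SL_n(k_0)$ too.

*Real points.* For real $t>1$, complex conjugation inverts the loops around $1$ and $\infty$. So $A$ and $T$ are self-adjoint for the polarization, which must be a multiple of the alternating form $l(pp')$. For $t<1$ it is $l(p\,Tp')$, which is not alternating. These represent the two $SL_n(k_0)$-orbits of symmetric forms of determinant $1$.

Hence the geometrically connected curve of polarized isomorphisms with $\bar V$ has points over every real completion of $F(\mu_{4N})^+$. Moret-Bailly's theorem ([HSBT], Prop. 2.1) gives a totally real point with $t$ close to $\infty$ above $2$. By [PT] its fibre is potentially automorphic. It is Steinberg above $2$, hence ordinary (see [BLGHT], §5, and [Ger]).

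*Removing monodromy.* Make a solvable base change and transfer to a definite unitary group, at small level. The reduction modulo $\varpi$ of the space of ordinary forms does not depend on a nebentypus of $2$-power order. Choose one with $n$ distinct components above $2$ and at each bad place. The resulting congruent form has no monodromy. (This is the base change argument of Skinner and Wiles.) ∎

**Proposition 3.4.** *Let $(K,E[2])$ be generic. Let $\Sigma$ be a finite set of finite places containing those above $2$ and those where $\bar V$ ramifies. For $v\in\Sigma$ let $\rho_v$ be a symplectic lift of $\bar V|_{G_{F_v}}$. Assume that $\rho_v$ is potentially unramified if $v\nmid2$. If $v\mid2$, assume that it is potentially a sum of crystalline characters, with weights more than $n$ apart. Fix a potentially unramified (resp. potentially crystalline) component through each $\rho_v$.*

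*Then $\bar V$ has a symplectic lift $T'$ which is Lie-irreducible and becomes automorphic over a totally real field. It lies on the chosen components, and at real places on a component through $\mathrm{Ind}\,T_2(E)$. Its remaining ramification is finite and avoids any given finite set of places.*

*Proof.* We follow Khare and Wintenberger [KW], after imposing two kinds of auxiliary conditions.

For each of the finitely many systems of imprimitivity of $\bar V$, Lemma 2.4(i) gives a test element which does not preserve all the summands. Choose a place of norm $\equiv1\bmod4$ with the corresponding Frobenius. Require inertia to act with one eigenvalue $\sqrt{-1}$ on the block, its inverse on the dual block, and all other eigenvalues $1$. Such a lift exists: lift Frobenius on the block so that the differences of its eigenvalues have very small valuation.

Suppose that a lift with this property were induced from that system. The $\sqrt{-1}$-eigenline would lie in one summand. This summand would be stable under Frobenius and would contain the whole block, contrary to the choice of the test element. So our lifts are not induced. Being regular, they are Lie-irreducible.

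Next choose a place $q_0$ with Frobenius as in (G1). Allow all lifts with values in $GL_1\times GSp_{n-2}$ whose second factor is unramified.

Let $R^{sp}$ be the global deformation ring with these conditions. The local rings have the usual dimensions [BeGe]. The presentation of the global ring over them gives $\dim R^{sp}\ge1-h^3$, where $h^3$ is the dimension of $H^3$ of the tangent Selmer complex. By Poitou–Tate, this group is dual to the space of invariant linear forms on $\mathfrak{sp}(\bar V)$ which kill $\mathrm{Lie}\,GL_1$ at $q_0$. Linear forms on $\mathfrak{sp}(\bar V)$ are quadratic forms on $\bar V$. The invariant ones are the multiples of $\sum x_yx_{\bar y}$, which does not kill $\mathrm{Lie}\,GL_1$. Hence $\dim R^{sp}\ge1$.

We now use Harris's tensor product trick ([BLGGT], §4.1). All extensions are chosen disjoint from the fields already in use. Take $r_0$ from Lemma 3.3. Enlarge $F'$ so that, above $2$, the extension $F'(i)/F'$ splits, $\bar V$ is trivial, $r_0$ is crystalline, and $\rho_v$ is a sum of crystalline characters. Choose a totally real $F_1/F'$ of degree $n$ with group $S_n$, split above $2$, in which inertia at some new place is a transposition.

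Choose algebraic conjugate self-dual characters $\theta,\theta'$ of $G_{F_1(i)}$ as follows. Above $2$, the summands of $\mathrm{Ind}\,\theta$ have the weights of the graded pieces of $r_0$, and those of $\mathrm{Ind}\,\theta'$ have the weights of the summands of $\rho_v$. Their reductions are equal, of order $\ell'$, and ramified at exactly one prime of $F_1$ above a new split place.

The representation $\rho'=r_0\otimes\mathrm{Ind}\,\theta'$ is regular, and its residual image over the cyclotomic tower is $H$. By [PT] and solvable base change it satisfies the hypotheses of Proposition 3.2 over some $\mathcal F$. We may assume that $\mathcal F$ kills all the ramification at odd places. By [BLGGT], §1.4, $\rho'$ lies above $2$ on the same components as $\rho_v\otimes\mathrm{Ind}\,\theta$.

So $r\mapsto r\otimes\mathrm{Ind}\,\theta$ defines a map $R\to R^{sp}$. It is finite, because $R^{sp}$ is generated by traces and a deformation over an integral quotient of $R^{sp}/\mathfrak m_R$ has finite image. Thus $R^{sp}$ has a point $T'$ of characteristic zero, and $T'\otimes\mathrm{Ind}\,\theta$ is automorphic.

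Restrict its compatible system to the fixed field of an $n$-cycle in $S_n$, and apply [PT] once more. The induction is now cyclic, so $T'\otimes\theta$ is potentially automorphic by [BLGGT], Lemma 2.2.4. Untwist and descend to the maximal totally real subfield. ∎

## 4. Regular representations

In this section we prove one implication of the parity conjecture for certain automorphic representations over a totally real field $F$.

**4.1** Let $V$ be a Lie-irreducible symplectic representation attached to a regular algebraic cuspidal representation $\pi$ of $GL_n/F$, with $8\mid n$ and $n>8$. Assume that $V$ has no monodromy at any finite place. At each embedding write its weights as $\frac12\pm a_j$ with $0<a_1<a_2<\cdots$, and assume that $a_1>10$ and $a_2-a_1>10$.

Let $g$ be a Hilbert newform with trivial central character and no supercuspidal component. Assume that $g$ has monodromy at some place $w$, and only at odd places where $V$ is unramified. Put $\sigma=\mathrm{ad}^0V_g$. Its weights at an embedding are $0,\pm b$; assume that $b=3$ or $a_1+1<b<a_1+3$.

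**Proposition 4.2.** *If $\varepsilon(V\otimes\sigma)=-1$, then $\dim H^1_f(F,V\otimes\sigma)$ is odd.*

The proof occupies the rest of this section. We shall use Thorne's theorem [Th2] that $H^1_f(F,\mathfrak g)=0$ for $\mathfrak g=\mathfrak{sp}(V)$, valid because $V$ is irreducible over $F(\mu_{2^\infty})$. By purity, $H^1_g=H^1_f$ locally for every representation whose Tate dual has negative weights.

**4.3** For $4\mid m$, let $G_m$ be the form of $SO_{2m+1}$ which is compact at infinity and split at all finite places. We recall the multiplicity formula ([Ar], [Ta]).

Each automorphic representation $\Pi$ has a parameter $\psi=\boxplus\,\pi_j[d_j]$, and hence a symplectic Galois representation $\rho_\Pi$. Each member of a local packet has a sign $\eta_v(\pi_j)$ for every $j$. A member of the global packet is automorphic if and only if
$$\prod_v\eta_v(\pi_j)=\prod_{i\ne j}\varepsilon(\pi_i\times\pi_j)^{\min(d_i,d_j)}\tag{2}$$
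for all $j$, and one of these conditions is redundant. The root number of two symplectic factors is $1$.

At a real place, give alternating signs to the ordered positive entries of the infinitesimal character. Then $\eta_v(\pi_j)$ is the product of the signs belonging to $\pi_j[d_j]$ ([Ta], [ChRe]). At a finite place, the cuspidal support of $\Pi_v$ determines the semisimplified Weil representation of $\rho_\Pi$ (Mœglin; see [Xu1], [Xu2]).

We need an auxiliary newform $\tau$ with trivial central character. At each embedding give it the weights $\frac12\pm a$ with $a=a_1-1$ or $a=a_2-1$. Changing this choice at one place changes $\eta_v(\pi)$. So we can arrange that
$$\prod_{v\mid\infty}\eta_v(\pi)=-1\quad\text{for}\quad\psi_0=\pi\boxplus\tau\boxplus\sigma[2].\tag{3}$$
By the mass formula there is such a form of prime level $w'$, for any $w'$ of large norm. Twisting by a quadratic character which is inert at $w'$ and split at the other bad and infinite places changes $\varepsilon(\tau\times\sigma)$. So we may assume that $\varepsilon(\tau\times\sigma)=\prod_{v\mid\infty}\eta_v(\tau)$.

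Below, $Y$ denotes one of $\sigma$, $\sigma(1)$, $V_\tau$. The monodromy at $w$ and $w'$ shows that $V\otimes Y$ is Lie-irreducible. Exactly half of its Hodge–Tate weights are positive. Hence $H^1_f(V\otimes Y)$ and $H^1_f(V\otimes Y^*)$ have the same dimension.

**4.4 Limits of automorphic forms.** Let $\Pi_0$ be automorphic on $G_m$, and let $S$ contain all bad places. Fix elements $g_j\in G_{F(\mu_{2^\infty})}$. For each $\nu$ choose places $q_j$ of norm $\equiv1\bmod2^{\nu+1}$, with Frobenius $\Phi_j$ tending to $g_j$. Let $\iota_j$ be generators of tame inertia, compatible with a fixed generator of $\mathbf Z_2(1)$.

At $q_j$ use the parahoric level with reductive quotient $GL_1^r\times SO_{2m-2r+1}$. Allow nebentypus characters factoring through a given homomorphism from the product of all the factors $GL_1$ to $\Delta_\nu=(\mathbf Z/2^\nu)^r$. Keep the level at $S$ fixed and small. The forms of the weight of $\Pi_0$, localized at $\Pi_0$, give a free $O[\Delta_\nu]$-module $\mathcal M_\nu$. Choose eigenvalues on $\Pi_0$ of the operators attached to the factors $GL_1$.

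Fix an element $z$ of the Bernstein centre at $S$, supported on the components of $\Pi_0$, with $z(\Pi_0)\ne0$. Scale it to preserve integral forms. Let $\mathcal P_\nu$ be the set of eigensystems with $z\ne0$ whose nebentypus characters and their inverses are distinct at each $q_j$. Let $\mathbf T_\nu\subset\prod_{\mathcal P_\nu}\bar{\mathbf Q}_2$ be the algebra generated by the unramified operators, the operators at the $q_j$, and $\Delta_\nu$.

*The eigensystem of $\Pi_0$ factors through $\mathbf T_\nu$ modulo a power of $\varpi$ which tends to infinity.* Indeed, choose $0\ne\Xi\in O[[\mathbf Z_2^r]]$ vanishing at the excluded characters. If an operator $h$ vanishes on $\mathcal P_\nu$, then $hz\,\Xi$ kills $\mathcal M_\nu$. By freeness, $hz\mathcal M_\nu\subset\mathrm{Ann}(\Xi)\mathcal M_\nu$. The augmentation of this annihilator tends to $0$, because $O[[\mathbf Z_2^r]]$ is a compact domain.

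Taking limits along an ultrafilter gives a homomorphism $\prod_\nu\mathbf T_\nu\to O$. A minimal prime contained in its kernel comes from an ultrafilter on $\bigsqcup\mathcal P_\nu$; the word "most" refers to these ultrafilters. Let $\mathbb K$ be the corresponding ultrapower of $\bar{\mathbf Q}_2$. Choose a valuation ring $\mathcal O$ of $\mathbb K$ centred on the kernel. It is henselian, with residue field $\Bbbk\supset L$. The ultraproduct $\mathbb V$ of the $\rho_\Pi$ has traces in $\mathcal O$, and they reduce to the traces of $\rho_{\Pi_0}$.

**4.5 Limits of Galois modules.** Let $\mathfrak G_\nu$ be the Galois group over $F$ of the maximal pro-$2$ extension, unramified outside $S\cup\{q_j\}$, of a fixed field splitting all our residual representations. Its number of generators is bounded. Choose surjections from a free profinite group on $\gamma_1,\dots,\gamma_d$ such that the images of the $\gamma_i$ in the quotient unramified outside $S$ do not depend on $\nu$.

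Let $\Lambda$ be the completed group algebra of this free group. Let $I_\nu\subset\Lambda$ be the common annihilator of the representations of $\mathfrak G_\nu$ which are semistable above $2$ over a fixed large field, with weights in a fixed large interval. The ring $\boldsymbol\Lambda=\prod_\nu\Lambda$ acts on $\mathbb V$, and $\prod I_\nu$ acts as zero. We need three observations.

(a) The $\mathcal O$-algebra generated by $\boldsymbol\Lambda$ in $\mathrm{End}\,\mathbb V$ is a finite $\mathcal O$-module. This follows from the finiteness of the universal Cayley–Hamilton algebra [WE].

(b) A $\Lambda$-lattice $Z$ has the finite presentation $\Lambda^d\otimes Z\to\Lambda\otimes Z\to Z$. So an $\mathcal O$-linear map from $Z\otimes\mathcal O$ commuting with the $\gamma_i$ is $\boldsymbol\Lambda$-linear. Likewise, integrality of an extension of $Z\otimes\mathcal O$ can be tested on the $\gamma_i$.

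(c) Consider a finite-dimensional $\boldsymbol\Lambda$-module over $\Bbbk$, killed by $\prod I_\nu$, on which $\prod O$ acts through the limit. Assume that its constituents are among $V$ and the $Y$. We call it a *limit module*.

Let $J\subset\Lambda$ be the annihilator of these constituents. It is finitely generated by (b), so the action factors through the limit map $\boldsymbol\Lambda\to\Lambda/J^e$, whose target is finite over $O$. Thus limit modules are defined by equations over $L$ and may be specialized to $L$. A lattice in such a specialization is, modulo any given power of $\varpi$, killed by $I_\nu$ for most $\nu$. By [Liu] its limiting restrictions above $2$ are de Rham. If the $\iota_j$ act trivially, it is a geometric representation of $G_{F,S}$.

The $\iota_j$ commute with the $\Phi_j$ on a limit module. Hence, if no $g_j$ has a common eigenvalue on $V$ and $Y$, the extensions of $Y$ by $V$ are classified by $H^1_f(F,V\otimes Y^*)\otimes\Bbbk$.

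**Lemma 4.6.** *If $\dim H^1_f(V\otimes\sigma)$ is even, there is $V'$ as in 4.1, with the weights of $V$ and unramified at $w'$, such that $\varepsilon(V'\otimes\sigma)=\varepsilon(V\otimes\sigma)$ and $H^1_f(V'\otimes Y^*)=0$ for all three $Y$.*

*Proof. A pairing.* A class $x\in H^1_f(V\otimes Y^*)$ gives an extension $Z_x$ of $Y$ by $V$. The kernel $W_x$ of $\mathrm{Sym}^2Z_x\to\mathrm{Sym}^2Y$ is an extension of $V\otimes Y$ by $\mathrm{Sym}^2V=\mathfrak g^*(1)$. Thorne's theorem and the Greenberg–Wiles formula give $H^1_f(\mathrm{Sym}^2V)=H^2_f(\mathrm{Sym}^2V)=0$. By the exact sequence of [FPR], every $y\in H^1_f(V\otimes Y)$ lifts uniquely to $\xi\in H^1_f(W_x)$.

A general element $\gamma$ of a small open subgroup of $G_{F(\mu_{2^\infty})}$ has distinct eigenvalues on $V$, none of which occurs on a $Y$. For such an eigenvalue $\alpha$, let $h_\alpha\in\mathfrak g$ act as $\pm1$ on the $\alpha^{\pm1}$-eigenlines and as $0$ on the others. Define the bilinear form
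$$B_{\gamma,\alpha}(x,y)=\langle\xi(\gamma)^0,h_\alpha\rangle,$$
where $\xi(\gamma)^0\in\mathrm{Sym}^2V$ is the projection to the $1$-eigenspace of $\gamma$.

Let $\mathcal N$ be the common kernel of $V$ and the $Y$. Multiplying $\gamma$ by the commutator of $\beta,\beta'\in\mathcal N$ adds $x(\beta)y(\beta')-x(\beta')y(\beta)$ to $\xi(\gamma)^0$. The five representations $V\otimes Y$, $V\otimes Y^*$ are absolutely irreducible and pairwise non-isomorphic. Restriction to $\mathcal N$ is injective on their cohomology, by the vanishing of Lie algebra cohomology. So evaluation on $\mathcal N$ spans all collections of linear maps from the Selmer groups to these representations.

It follows that the span of the $B_{\gamma,\alpha}$ contains every alternating form if $Y=\sigma$, and every bilinear form for the other two $Y$. By the parity assumption, there are $g_j,\alpha_j$ and non-zero integers $t_j$ such that $B=\sum t_jB_{g_j,\alpha_j}$ is non-degenerate for all three $Y$.

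*Deformation.* Apply 4.4 on $G_{n/2}$ to a form $\Pi_0$ with parameter $\pi$. Take $r=1$, the eigenvalues tending to $\alpha_j$, and the homomorphism $\iota_j\mapsto t_j$. Choose $z$ to vanish wherever two constituents of a local Weil representation differ by the norm character.

For most $\Pi$, the representation $V'=\rho_\Pi$ is irreducible on the subgroup generated by $n!$-th powers, since $V$ is. So it is not induced, and it is Lie-irreducible by regularity. It has no monodromy. Its local root numbers twisted by $\sigma$ are those of $V$: at $S$ they are constant on the Bernstein component, and at $q_j$ they equal $1$.

Suppose that $H^1_f(V'\otimes Y^*)\ne0$ for most $\Pi$. We obtain a non-split extension of $Y$ by $\mathbb V$. By (a) and (b) it has an $\mathcal O$-lattice with non-split reduction, say $Z_x$ with $x\ne0$.

By Hensel's lemma we can choose a basis with the following property. The matrices of the $\gamma_i$ differ from those of an $\mathcal O$-linear combination of Selmer extensions of $Y$ by $V$ by a pair $(c,x')\equiv0$. Here $c$ lies in a fixed complement to the coboundaries for $\mathrm{End}\,V$, and $x'$ in a fixed complement to the Selmer cocycles. This pair is non-zero, because $\iota_j$ acts non-trivially on $\mathbb V$.

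Divide the pair by an entry of least valuation and reduce. By (b) we get a first-order deformation of $Z_x$ which is a limit module. Its class $\eta$ has coefficients in $W_x^*(1)\subset\mathrm{End}\,Z_x$ and lifts a class $\bar c$ with coefficients in $\mathfrak g$. By (c) and our choice of complements, $\bar c\ne0$. Moreover $\bar c(\iota_j)=s\,t_jh_{\alpha_j}$ for one scalar $s$, and $s\ne0$ by Thorne's theorem.

Specialize to $L$, and apply the global reciprocity law to $\xi\cup\eta$ modulo increasing powers of $\varpi$. In the limit the terms at $S$ vanish, since both classes lie in $H^1_f$ there. The terms at the $q_j$ give $s\,B(x,y)=0$ for all $y$. This contradicts $x\ne0$. ∎

**4.7 Proof of Proposition 4.2.** Suppose that the dimension is even. By Lemma 4.6 we may assume that $H^1_f(V\otimes Y^*)=0$ for all three $Y$.

In the packet of $\psi_0$ on $G_{n/2+4}$, take at each finite place the Langlands quotient with trivial character. By (2), (3) and the choice of $\tau$, this gives an automorphic representation $\Pi_0$. Apply 4.4 with one general element $g_1$, with $r=3$, and with the eigenvalues belonging to $\sigma$.

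*For most $\Pi$, the representation $V$ is a constituent of $\rho_\Pi$.* Let $\mathbb V_1$ be the irreducible constituent of $\mathbb V$ whose reduction contains $V$. Suppose that this reduction also contains some $Y$. The projective cover of $Y$ over the order of (a) is then a lattice in $\mathbb V_1$, so its reduction contains $V$. As in Ribet's lemma, we get a non-split extension of one of the $Y$ by $V$. This contradicts (c).

So $\mathbb V_1$ reduces to $V$. The six ramified characters at $q_1$ do not occur in it, because their Frobenius values reduce to eigenvalues on $\sigma$. Since $\Phi_1$ has residually distinct eigenvalues on $\mathbb V_1$, inertia at $q_1$ acts trivially. If $\mathbb V_1\not\cong V\otimes\mathbb K$, the leading term of their difference, taken as in 4.6, is a non-zero class in $H^1_f(\mathfrak g)\otimes\Bbbk$. This is impossible.

Thus $\rho_\Pi=V\oplus Z$ for most $\Pi$, with $\dim Z=8$. Every constituent of $Z$ has dimension $>1$ and is ramified at $w$ or $w'$, since this holds for the $Y$. Fix such a $\Pi$.

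*The parameter of $\Pi$ contains $\pi$.* The representation $V$ occurs in $\rho_{\pi_1}$ for a cuspidal factor $\pi_1$ with $d_1=1$. By [PT], Thm. 1.7, $\rho_{\pi_1,\lambda}$ is irreducible for some $\lambda$ prime to $ww'$. By Chebotarev, each element of $\ker\rho_{\pi,\lambda}$ has on it the eigenvalue $1$ with multiplicity at least $n$, in dimension at most $n+8$.

Average the trace over a maximal compact subgroup of the Zariski closure of this kernel. As $n>8$, we find a fixed vector. The kernel is normal, so it acts trivially. Hence $\pi_1$ is unramified at $w$ and $w'$, and $\rho_{\pi_1}$ contains no constituent of $Z$. Therefore $\pi_1=\pi$.

*The parameter is generic.* A factor with $d_j\ge2$ has repeated inertial characters at $q_1$, so it contains none of the six ramified ones. It would be a sum of two characters, which $Z$ does not contain.

*The signs.* Let $v$ be finite; then $\Pi_v$ is tempered. As $\pi_v$ has no monodromy, $\eta_v(\pi)$ is the product of the signs of the irreducible symplectic Weil representations occurring in $\pi_v$ with odd multiplicity. There are none for $v\notin S$.

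For $v\in S$, the rest of the parameter has the inertial type of a sum of characters. So it involves none of these representations. By Mœglin's description of cuspidal supports [Xu1], their signs are those of the supercuspidal representation of an orthogonal group in the support of $\Pi_v$. This representation is the same as for $\Pi_{0,v}$, and it has trivial character.

Hence $\eta_v(\pi)=1$ at all finite places, and $\prod_v\eta_v(\pi)=-1$ by (3). For a generic parameter this contradicts (2). ∎

## 5. Main Results

Let $F$ be totally real. Let $(K_i,U_i)$, for $1\le i\le r$, be generic, with $r\ge3$ odd. Let $N_i$ be the induction to $F$ of the root lattice $A_2\otimes\mathbf Z_2$, on which $G_{K_i}$ acts through $U_i$.

**Lemma 5.1.** *Let $T_i'$ be lifts as in Proposition 3.4. If the weights of $W'=T'_1\otimes\cdots\otimes T'_r(\frac{1-r}2)$ are more than $20$ apart at each embedding, then $\delta(W')=1$.*

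*Proof.* A simple factor of the monodromy Lie algebra acting on two of the $T_i'$ would produce a repeated weight. So $W'$ is Lie-irreducible.

Choose a semistable curve $E_0:y^2=x(x-a)(x+b)$ over $\mathbf Q$ which is multiplicative at $2$ and at two odd primes, and good below the odd places where $W'$ ramifies. By [PT], $W'$ and $E_0$ are automorphic over a totally real Galois extension of $F$. By Solomon's induction theorem and solvable descent, we may assume that they are automorphic over $F$.

Transfer $E_0$ to a definite quaternion algebra ramified at one or two odd places. At a level which is small above $2$, the nearly ordinary forms modulo $\varpi$ do not depend on the weight (Hida). So, in any even weights $\ge4$, there is a form $g$ satisfying the conditions of Lemma 1.6 and the conditions at finite places in 4.1.

At each finite place either $W'$ is unramified, or the Weil–Deligne representation of $\sigma$ is $1\oplus\chi\oplus\chi^{-1}$. In both cases $\varepsilon_v(W'\otimes\sigma)=\varepsilon_v(W')$. At a real place the ratio of these signs is $1$ if $b=3$, and $-1$ if $a_1<b<a_2$. We can therefore choose the weights so that $\varepsilon(W'\otimes\sigma)=-1$. Proposition 4.2 and Lemma 1.6 give $\delta(W')=\delta(W'\otimes\sigma)=1$. ∎

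**Theorem B.** *Let $E_1/K_1$ satisfy $E_1[2]\cong U_1$, and put $W=\mathrm{Ind}_{K_1}^FT_2(E_1)\otimes N_2\otimes\cdots\otimes N_r$. Then $\delta(W)=1$.*

*Proof.* Let $\Sigma$ consist of the places above $2$ and the finite places where some factor ramifies. At a place $w$ of $K_i$ above $\Sigma$, lift the cubic character defining $U_i$ to a character of $(M_i\otimes K_{i,w})^\times$ whose induction has determinant $\omega$. Take it locally algebraic with rapidly increasing weights if $w\mid2$, and finitely ramified otherwise. Inducing to $F$ gives local lifts to which Proposition 3.4 and Lemma 5.1 apply. Let $W'$ be the resulting representation.

Both $W$ and $W'$ come from pairs, in which $N$ is the product of the last $r-1$ factors with the quadratic form $\frac12\langle x,x\rangle$. Modulo $\varpi$ both forms vanish on pure tensors and have the same polar form. So the two pairs have the same reduction.

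At an odd place outside $\Sigma$, at most one $T'_i$ ramifies if the auxiliary places are chosen distinct. The trace of a complex conjugation on $N_2\otimes\cdots\otimes N_r$ is divisible by $4$, and on the product of the lifts it is $0$. Lemmas 1.3 and 5.1 and Corollary 1.5 give
$$\delta(W)=\prod_{v\in\Sigma}\lambda_v(W)\lambda_v(W')\prod_{v\mid\infty}\varepsilon_v(W)\varepsilon_v(W').\tag{4}$$

We evaluate the right side by globalizing the same local data over totally real fields. For $i\ge2$ choose $(K_i^\flat,U_i^\flat)$ by Lemma 2.2(ii), and let $\Sigma'$ be the set of their ramified places. Choose $(K_1^\flat,U_1^\flat)$ by the same lemma applied to $\Sigma\cup\Sigma'$. By weak approximation in the cubic field, there is a curve $E_1^\flat$ with this $2$-torsion which is arbitrarily close to $E_1$ above $\Sigma\cup\Sigma'$. This defines $W^\flat$. Construct $W'^\flat$ with the same components at $\Sigma$ as $W'$.

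At each odd place outside $\Sigma$, either both first factors or both second factors of the new pairs are unramified. So (4) holds for $W^\flat,W'^\flat$, with the same set $\Sigma$. Its right side is unchanged, by Lemma 1.4(i), (ii) and the local constancy of root numbers ([DD2], §3). Hence $\delta(W)=\delta(W^\flat)$.

Each $N_i^\flat$ is a difference of permutation representations of totally real fields. So $\delta(W^\flat)$ is a product of signs $\delta(T_2(E_1^\flat))$ over totally real fields. These equal $1$ by [GM]. ∎

Green and Maistret [GM] proved that $\delta(T_2(E))$ depends only on $K$ and $U=E[2]$. Denote it by $\delta(K,U)$.

**Lemma 5.2.** *Let $(K_j,U_j)$ be a finite collection as in 2.1, not necessarily surjective. If $\sum_jt_{K_j,U_j}$ vanishes on the elements of odd order in $G_F$, then $\prod_j\delta(K_j,U_j)=1$.*

*Proof.* Let $G$ be a finite Galois group through which all the data factor. By Solomon's theorem, an odd multiple of the trivial character is an integral combination of permutation characters induced from $2$-hyperelementary subgroups. Changing the base field, we may assume that $G=C\rtimes P$, with $C$ cyclic of odd order and $P$ a $2$-group. Then $K_j$ corresponds to a subgroup $C_j\rtimes P_j$ with $P_j\subset P$.

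If $U_j(C_j)=1$, the curve has a rational point of order $2$, and $\delta=1$ by [DD2]. Otherwise $U_j$ is the natural map to $(C_j/C_j^3)\rtimes\{\pm1\}$. If moreover $P_j\ne P$, this map extends to an overgroup of index $2$. The curve can then be chosen over a subfield of index $2$, and again $\delta=1$ by [DD2]. In both cases the trace vanishes on $C$.

The remaining terms are determined by $C_j$. Their traces on $C$ are the characteristic functions of the sets $C_j\smallsetminus C_j^3$, which are linearly independent. So each of these terms occurs an even number of times. ∎

**Theorem A.** *If $E/K$ satisfies (Cyc), then $(-1)^{s_2(E/K)}=w(E/K)$.*

*Proof.* Put $U=E[2]$.

(I) *$U$ is not surjective.* Then $E$ has a point of order $2$ over $K$ or over a cyclic cubic extension. Neither side of the conjecture changes in a cyclic cubic extension, so [DD2] applies.

(II) *$U$ is surjective.* Put $F=K\cap\mathbf Q(\mu_{2^\infty})$. By (Cyc) this field is totally real and (G0) holds. Consider $t=t_{K,U}$ on the compact set $\Omega$ of elements of odd order in $G_F$.

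Let $t(\gamma)=1$. By Lemma 2.2(i) and compactness, some non-empty product of traces of generic data equals $1$ at $\gamma$ and vanishes wherever $t$ does. By compactness again, finitely many such products $m_j$ satisfy
$$t=1+\prod_j(1+m_j)\quad\text{on }\Omega.$$
Thus $t$ is a sum of monomials $t_{K_1,U_1}\cdots t_{K_r,U_r}$ in generic traces. These functions are idempotent, so we may take $r\ge3$ odd.

Let $K_i'/K_i$ be the cubic extension given by $U_i$. Modulo $2$, the function $t_{K_i,U_i}$ is the permutation character of the algebra $K_i'\times K_i$. So the monomial is the total trace of the restrictions of $U_1$ to the factors of $K_1\otimes_F\bigotimes_{i\ge2}(K_i'\times K_i)$. The product of the corresponding signs is the sign $\delta(W)$ of Theorem B, which is $1$. Lemma 5.2 now gives $\delta(K,U)=1$. ∎

## 6. Motives of higher weight

Applying Lemma 1.6 to $\mathrm{Ind}_K^FT_2(E)$ extends Theorem A to Bloch–Kato Selmer groups which are not Selmer groups of abelian varieties.

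**Theorem A′.** *Let $E/K$ satisfy (Cyc), and let $F\subset K$ be totally real. Let $g$ be a Hilbert newform over $F$ satisfying the conditions of Lemma 1.6 for $T=\mathrm{Ind}_K^FT_2(E)$. Then, for every $j\ge0$, the representation $V=V_2(E)\otimes\mathrm{Sym}^{2j}V_g(-j)$ of $G_K$ satisfies*
$$(-1)^{\dim H^1_f(K,V)}=\varepsilon(V).$$

I have not been able to remove (Cyc), so the full $2$-parity conjecture for elliptic curves is not proved here. The condition enters only through (G0), which provides the Taylor–Wiles places in Proposition 3.2.

## References

[Al] P. Allen, *Deformations of polarized automorphic Galois representations and adjoint Selmer groups*, Duke Math. J. **165** (2016).

[Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. **61**, 2013.

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.

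[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. **179** (2014).

[BLGHT] T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy II*, Publ. RIMS **47** (2011).

[BeCh] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque **324** (2009).

[BeGe] R. Bellovin, T. Gee, *G-valued local deformation rings and global lifts*, Algebra Number Theory **13** (2019).

[Br] S. Brochard, *Proof of de Smit's conjecture: a freeness criterion*, Compositio Math. **153** (2017).

[Ce] K. Česnavičius, *The p-parity conjecture for elliptic curves with a p-isogeny*, J. Reine Angew. Math. **719** (2016).

[ChRe] G. Chenevier, D. Renard, *Level one algebraic cusp forms of classical groups of small rank*, Mem. AMS **237** (2015).

[CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. Math. IHÉS **108** (2008).

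[DD1] T. and V. Dokchitser, *On the Birch–Swinnerton-Dyer quotients modulo squares*, Ann. of Math. **172** (2010).

[DD2] T. and V. Dokchitser, *Root numbers and parity of ranks of elliptic curves*, J. Reine Angew. Math. **658** (2011).

[FPR] J.-M. Fontaine, B. Perrin-Riou, *Autour des conjectures de Bloch et Kato*, Proc. Sympos. Pure Math. **55**, Part 1, 1994.

[Geh] T. Gehrunger, *The parity conjecture for semistable genus-2 Jacobians*, arXiv:2612.48326.

[Ger] D. Geraghty, *Modularity lifting theorems for ordinary Galois representations*, Math. Ann. **373** (2019).

[GM] H. Green, C. Maistret, *The 2-parity conjecture for elliptic curves with isomorphic 2-torsion*, Proc. R. Soc. A **478** (2022).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[HSBT] M. Harris, N. Shepherd-Barron, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy*, Ann. of Math. **171** (2010).

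[Kan] W. Kantor, *Subgroups of classical groups generated by long root elements*, Trans. AMS **248** (1979).

[Kat] N. Katz, *Another look at the Dwork family*, Progr. Math. **270**, 2009.

[KW] C. Khare, J.-P. Wintenberger, *Serre's modularity conjecture II*, Invent. Math. **178** (2009).

[Ki] M. Kisin, *Potentially semi-stable deformation rings*, J. AMS **21** (2008).

[KMR] Z. Klagsbrun, B. Mazur, K. Rubin, *Disparity in Selmer ranks of quadratic twists of elliptic curves*, Ann. of Math. **178** (2013).

[Liu] T. Liu, *Torsion p-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. ÉNS **40** (2007).

[MR] B. Mazur, K. Rubin, *Finding large Selmer rank via an arithmetic theory of local constants*, Ann. of Math. **166** (2007).

[Mo] P. Monsky, *Generalizing the Birch–Stephens theorem I*, Math. Z. **221** (1996).

[Ne1] J. Nekovář, *On the parity of ranks of Selmer groups II*, C. R. Acad. Sci. Paris **332** (2001).

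[Ne2] J. Nekovář, *Some consequences of a formula of Mazur and Rubin for arithmetic local constants*, Algebra Number Theory **7** (2013).

[PT] S. Patrikis, R. Taylor, *Automorphy and irreducibility of some l-adic representations*, Compositio Math. **151** (2015).

[PR] B. Poonen, E. Rains, *Self cup products and the theta characteristic torsor*, Math. Res. Lett. **18** (2011).

[Qi] L. Qian, *Potential automorphy for $GL_n$*, Invent. Math. **231** (2023).

[SU] C. Skinner, E. Urban, *Sur les déformations p-adiques de certaines représentations automorphes*, J. Inst. Math. Jussieu **5** (2006).

[Ta] O. Taïbi, *Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups*, J. Eur. Math. Soc. **21** (2019).

[Th1] J. Thorne, *A 2-adic automorphy lifting theorem for unitary groups over CM fields*, Math. Z. **285** (2017).

[Th2] J. Thorne, *On the vanishing of adjoint Bloch–Kato Selmer groups of irreducible automorphic Galois representations*, arXiv:2207.04925.

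[WE] C. Wang-Erickson, *Algebraic families of Galois representations and moduli spaces*, Math. Ann. **371** (2018).

[Xu1] B. Xu, *On the cuspidal support of discrete series for p-adic quasisplit Sp(N) and SO(N)*, Manuscripta Math. **154** (2017).

[Xu2] B. Xu, *On Mœglin's parametrization of Arthur packets for p-adic quasisplit Sp(N) and SO(N)*, Canad. J. Math. **69** (2017).
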